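\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\D{{\mathbb D}}
\newcommand\X{{\mathcal X}}
\newcommand\F{{\mathcal F}}

\title[Manifolds which are hyperbolic at one point]{On the canonical bundle of complex manifolds which are hyperbolic at one point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q45, 53C55, 32J18}

\begin{document}

\begin{abstract}
We study compact complex manifolds whose Kobayashi-Royden metric is nondegenerate at a single point. We prove that such a manifold is projective, with ample canonical bundle, if it carries a Hermitian metric of nonpositive holomorphic sectional curvature or if its universal covering is Stein. No K\"ahler assumption is made. In particular, Lang's prediction that pseudo-hyperbolic manifolds are of general type holds in these two classes. We also bound the canonical volume from below in terms of the Kobayashi-Royden metric.
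\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic complex manifolds were introduced by Kobayashi, see \cite{Kob}. Let $(M,\omega)$ be a compact connected Hermitian manifold of complex dimension $n\geq 1$, let $\D\subseteq\C$ be the unit disc and set
$$
\kappa(x):=\inf\left\{\frac{1}{|f'(0)|}\quad\middle|\quad f\colon\D\to M \mbox{ holomorphic},\ f(0)=x\right\}.
$$
This is the infimum of the Kobayashi-Royden metric over the unit vectors at $x$, and it is an upper semicontinuous function of $x$ \cite{Roy}. We say that $M$ is {\em hyperbolic at $x$} if $\kappa(x)>0$. The condition does not depend on $\omega$. It holds at every point of a Kobayashi hyperbolic manifold, and at every point outside $Z$ if $M$ is Kobayashi hyperbolic modulo a closed subset $Z$. When $Z$ can be taken to be a proper analytic subset, $M$ is called {\em pseudo-hyperbolic}.

Kobayashi conjectured that hyperbolicity forces the canonical bundle $K_M$ to be ample, and Lang \cite{Lang} conjectured that pseudo-hyperbolic projective manifolds are of general type. Both questions make sense on an arbitrary compact complex manifold, where they include the problem of showing that $M$ is algebraic.

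\medskip
Kobayashi's conjecture was recently proved in \cite{OAI} for K\"ahler manifolds. The K\"ahler assumption was then removed by Qin and Tian \cite[Theorem A]{QT} and by Li, Sun, Wang and Zhou \cite[Theorem 9.4]{LSWZ}. These theorems concern manifolds containing no entire curves.

Entire curves may occur when the holomorphic sectional curvature is only nonpositive. After the work of Wu and Yau \cite{WY} and of Tosatti and Yang \cite{TY}, Diverio and Trapani \cite{DT} proved that $K_M$ is ample if $M$ has a K\"ahler metric whose holomorphic sectional curvature is nonpositive, and negative at one point. Yang and Zheng \cite{YZ} conjectured the same for Hermitian metrics. On manifolds which are already known to be K\"ahler, their conjecture was proved by Wan \cite{Wan}, and Tang \cite{Tang} showed that nonpositive curvature implies that $K_M$ is nef.

\medskip
Here we consider Lang's question on manifolds which may contain entire curves and are not known to be K\"ahler. Holomorphic sectional curvature always refers to the Chern connection. The paper is devoted to the next theorem.

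\begin{theorem}\label{main}
Let $(M,\omega)$ be a compact connected Hermitian manifold of complex dimension $n$ satisfying at least one of the following conditions:
\begin{enumerate}
\item[1.] the holomorphic sectional curvature of $\omega$ is nonpositive;
\item[2.] the universal covering of $M$ is Stein.
\end{enumerate}
If $M$ is hyperbolic at one point, then $M$ is projective and $K_M$ is ample. Moreover,
\begin{equation}\label{volume}
\int_M c_1(K_M)^n\geq\left(\frac{n}{2\pi e}\right)^n\int_M\kappa^{2n}\,\omega^n\,.
\end{equation}
\end{theorem}

Thus a manifold in either class is canonically polarized, or else every one of its points is the centre of discs with arbitrarily large derivative. Nothing is assumed about the set where $\kappa$ vanishes, except that it is not all of $M$.

The hypotheses do not imply hyperbolicity. For instance, the theta divisor of a bielliptic non-hyperelliptic curve of genus $3$ satisfies condition 1, is pseudo-hyperbolic by \cite{Yam}, and contains an elliptic curve. On the other hand, the blow-up of a hyperbolic surface at a point shows that conditions 1 and 2 cannot simply be dropped.

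Theorem \ref{main} does not answer Lang's question for all compact complex manifolds. Nor does it prove the conjecture of Yang and Zheng, because we do not know whether negativity of the curvature at one point implies hyperbolicity at some point. It shows that a counterexample to that conjecture would have $\kappa\equiv 0$.

\medskip
From \cite{OAI} we take the idea of maximizing the Green integral of the Ricci form plus the squared norm of the central derivative, and of varying a maximizer along a holomorphic frame which is unitary on the boundary. In that paper the maximizer comes from Brody's derivative bound and a K\"ahler area penalty, and neither is available in our setting. We show instead that the discs whose boundary stays in a tube around the boundary of a given disc form a compact family, with a radius of the tube which {\em does not depend on the given disc}. A logarithmic barrier then localizes the variational problem at a cost which is absorbed by the determinant of the frame. The outcome is a lower bound, at the hyperbolic point, for all supersolutions of the K\"ahler-Einstein equation. Perron's method turns it into a positive current in $c_1(K_M)$ with nonzero Monge-Amp\`ere mass.

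\section{Definition of the Ricci integral and of the tubes}

We write $\omega=\sqrt{-1}\,g_{j\bar k}\,dw^j\wedge d\bar w^k$ and regard a real $(1,1)$-form $\alpha$ as the Hermitian form $\alpha(v)=\alpha_{j\bar k}v^j\bar v^k$ on the holomorphic tangent bundle $TM$. We put $|v|^2=\omega(v)$, we use this norm to measure distances, and we set $\det\alpha=\alpha^n/\omega^n$. The Chern-Ricci form is $\rho=-\sqrt{-1}\,\partial\bar\partial\log\det(g_{j\bar k})$, and for a function $\chi$ we let
$$
\theta_\chi:=-\rho+\sqrt{-1}\,\partial\bar\partial\chi\,.
$$
The Gram determinant of a frame $E$ with respect to $\omega$ is denoted by $|\det E|^2$. The mean of a function on the circle $|z|=r$ is $\langle\,\cdot\,\rangle_r$, and we omit $r$ when $r=1$. The open ball of radius $a$ about the origin of $\C^n$ is $B_a$.

By a {\em disc} we mean a holomorphic map from a neighbourhood of $\overline\D$ to $M$. For a holomorphic map $f\colon\D\to M$ and $0<r<1$, define the {\em Ricci integral}
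$$
I(f,r):=\frac2\pi\int_{|z|<r}\log\frac{r}{|z|}\,\rho(f'(z))\,dA(z)\,.
$$
If $f$ is a disc, we write $I(f)=I(f,1)$. For every holomorphic frame $E$ of $f^*TM$, Jensen's formula gives
\begin{equation}\label{jensen}
I(f,r)=\log|\det E(0)|^2-\langle\log|\det E|^2\rangle_r\,.
\end{equation}

\begin{lemma}\label{tube}
There is a constant $L\geq1$, depending only on $(M,\omega)$, with the following property. For every disc $f_0$ there are an open annulus $\mathbb A\supseteq\partial\D$ and a holomorphic map $\Phi\colon \mathbb A\times B_2\to M$ such that $\Phi(z,0)=f_0(z)$, each $\Phi(z,\cdot)$ is injective, $|\partial_z\Phi|$ is bounded and
\begin{equation}\label{bilip}
L^{-1}|v|\leq|\partial_\xi\Phi(z,\xi)\,v|\leq L|v|\,,\quad\mbox{for all }(z,\xi)\in \mathbb A\times B_2\,,\ v\in\C^n\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\overline M$ be the conjugate manifold. The diagonal of $M\times\overline M$ is compact and totally real, so it has a Stein neighbourhood \cite{Gra}. On this neighbourhood ${\rm pr}_1^*TM$ has a holomorphic connection, which restricts to a holomorphic affine connection on each slice $M\times\{p'\}$. The associated exponential maps ${\rm Exp}_{(p,p')}$ send a neighbourhood of $0\in T_pM$ to $M$, depend holomorphically on all variables, and have differential equal to the identity at $0$. By compactness there is $a>0$ such that, for $(p,p')$ close to the diagonal, ${\rm Exp}_{(p,p')}$ is defined and injective on $\{|v|<8a\}$, and its differential changes norms by a factor between $\frac12$ and $2$.

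Trivialize $f_0^*TM$ near $\overline\D$ and approximate $a$ times a continuous unitary frame over $\partial\D$ by Laurent polynomials. This gives a holomorphic frame $E$ near $\partial\D$ with $\frac a2|\xi|\leq|E(z)\xi|\leq2a|\xi|$. The map $z\mapsto(f_0(z),f_0(1/\bar z))\in M\times\overline M$ is holomorphic near $\partial\D$ and sends $\partial\D$ to the diagonal. Hence
$$
\Phi(z,\xi):={\rm Exp}_{(f_0(z),f_0(1/\bar z))}(E(z)\xi)
$$
has the required properties on a thin annulus, with $L=\max\{4a,4/a\}$.
\end{proof}

We call $\Phi$ a {\em tube} around $f_0$, and we fix one for each disc. The annulus and the bound on $\partial_z\Phi$ depend on $f_0$. The function
$$
u(z,\xi):=\log|\det\partial_\xi\Phi(z,\xi)|^2
$$
is smooth and bounded, and $\sqrt{-1}\,\partial\bar\partial u=-\Phi^*\rho$.

Let $0<\epsilon<1$ and let $\tau>0$ be so small that the closure of $S_\tau:=\{1-\tau<|z|<1\}$ lies in $\mathbb A$. We denote by $\X=\X(f_0,\epsilon,\tau)$ the set of holomorphic maps $f\colon\D\to M$ such that $f(0)=f_0(0)$ and
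$$
f(z)=\Phi(z,\xi_f(z))\quad\mbox{on }S_\tau\,,
$$
where $\xi_f$ is holomorphic, $|\xi_f|\leq1$ on $S_\tau$, and the radial limits $\xi_f^*$ satisfy $|\xi_f^*|\leq\epsilon$ almost everywhere on $\partial\D$. We put $f^*(\zeta)=\Phi(\zeta,\xi_f^*(\zeta))$ and give $\X$ the topology of locally uniform convergence. Note that $f_0\in\X$, with $\xi_{f_0}=0$.

The Fourier coefficients of $\xi_f^*$ are the Laurent coefficients of $\xi_f$. Consequently $f\mapsto\xi^*_f$ is injective and continuous from $\X$ to $L^2(\partial\D,\C^n)$ with the weak topology. Together with Montel's theorem, this also shows that $\X$ is closed in the space of holomorphic maps $\D\to M$.

If $f\in\X$ and $E$ is a holomorphic frame of $f^*TM$, then $\log|\det E|^2-u(z,\xi_f(z))$ is harmonic on $S_\tau$. By \eqref{jensen},
$$
\ell(f,r):=I(f,r)+\langle u(z,\xi_f(z))\rangle_r
$$
is therefore an affine function of $\log r$ for $1-\tau<r<1$. Its limit $\ell(f)$ as $r\to1$ is a fixed linear combination of its values at two fixed radii, so $\ell$ is continuous on $\X$. We can thus define
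\begin{equation}\label{Irough}
I(f):=\lim_{r\to1}I(f,r)=\ell(f)-\langle u(\zeta,\xi_f^*)\rangle\,,\quad\mbox{for }f\in\X\,.
\end{equation}

\section{Compactness of the discs in a tube}\label{SecComp}

If the holomorphic sectional curvature of $\omega$ is nonpositive, then $\log|f'|$ is subharmonic for every holomorphic map $f\colon\D\to M$, because curvature decreases in subbundles. This fact underlies the extension theorems of Griffiths and Shiffman \cite{Gri,Shi}. We only need the following consequence: there is $\Lambda\geq1$ such that
\begin{equation}\label{MP}
\max_{|z|\leq r}|f'|\leq\Lambda\left(\max_{|z|=r}|f'|+\frac1{1-r}\right)
\end{equation}
for all holomorphic maps $f\colon\D\to M$ and all $0<r<1$.

\begin{prop}\label{compact}
Assume that \eqref{MP} holds, or that the universal covering of $M$ is Stein. Then there is $\epsilon\in(0,1)$, depending only on $(M,\omega)$, such that for every disc $f_0$ and every sufficiently small $\tau$ the set $\X=\X(f_0,\epsilon,\tau)$ is compact and
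\begin{equation}\label{half}
|\xi_f|\leq\tfrac12\quad\mbox{on }S_\tau\,,\quad\mbox{for every }f\in\X\,.
\end{equation}
\end{prop}

\begin{proof}
Assume first \eqref{MP}. Define $\sigma$ and $\epsilon$ by
$$
\sigma=\frac1{32L\Lambda}\,,\qquad\epsilon^\sigma=\frac1{12L^2\Lambda}\,.
$$
Given $f_0$, let $N$ be a bound for $|\partial_z\Phi|$ and take $\tau$ with $N\tau\leq1$. Put $r_1=1-\tau+\sigma\tau$ and $r_2=1-\tau+2\sigma\tau$.

Let $f\in\X$. The three circles theorem and the concavity of the logarithm give $|\xi_f|\leq\epsilon^\sigma$ for $r_1\leq|z|<1$. By Cauchy's estimate, $|\xi_f'|\leq\epsilon^\sigma/(\sigma\tau)$ on $|z|=r_2$. Since $f'=\partial_z\Phi+\partial_\xi\Phi\,\xi_f'$ and $1-r_2\geq\tau/2$, inequality \eqref{MP} yields
\begin{equation}\label{inner}
|f'|\leq\Lambda\left(N+\frac{L\epsilon^\sigma}{\sigma\tau}+\frac2\tau\right)\quad\mbox{on }|z|\leq r_2\,.
\end{equation}
On $1-\tau<|z|\leq r_2$ we have $|\xi_f'|\leq L(|f'|+N)$. Integrating inwards from $|z|=r_2$ along radial segments, whose length is at most $2\sigma\tau$, we find
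$$
|\xi_f|\leq\epsilon^\sigma+2L^2\Lambda\epsilon^\sigma+4L\Lambda\sigma(N\tau+1)\leq3L^2\Lambda\epsilon^\sigma+8L\Lambda\sigma=\tfrac12\,.
$$
This proves \eqref{half}. The family $\X$ is equicontinuous on $|z|\leq r_2$ by \eqref{inner}, and it is normal on $S_\tau$ by Montel's theorem. Being closed, it is compact.

\medskip
Assume now that the universal covering $\tilde M$ is Stein. For $p\in\tilde M$, the holomorphically convex hulls of the closed metric balls centred at $p$ are compact, and they decrease to $\{p\}$ as the radius goes to zero. The deck group acts cocompactly by holomorphic isometries. Hence there is $\epsilon\in(0,1)$ such that the hull of any closed ball of radius $L\epsilon$ lies in the concentric ball of radius $1/(4L)$.

Given $f_0$, lift it and its tube to maps $\tilde f_0$ and $\tilde\Phi$ with values in $\tilde M$. Each $f\in\X$ has a lift $\tilde f$ equal to $\tilde\Phi(z,\xi_f(z))$ on $S_\tau$. If $h$ is holomorphic on $\tilde M$, then $h\circ\tilde f$ is bounded, so it is the Poisson integral of its boundary values. Therefore $|h\circ\tilde f|$ is at most the Poisson integral of the continuous function
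$$
m_h(\zeta):=\max_{|\xi|\leq\epsilon}|h(\tilde\Phi(\zeta,\xi))|\,,\quad\zeta\in\partial\D\,.
$$
In particular all the maps $\tilde f$ take values in the hull of $\tilde\Phi(\partial\D\times\overline B_\epsilon)$, which is compact. Embedding $\tilde M$ in a Euclidean space and applying Montel's theorem, we see that $\X$ is compact.

Suppose that \eqref{half} fails along a sequence $\tau_j\to0$. Then there are $f_j\in\X(f_0,\epsilon,\tau_j)$ and $z_j\in S_{\tau_j}$ such that, up to a subsequence, $z_j\to\zeta\in\partial\D$ and $\xi_{f_j}(z_j)\to\xi$, with $\frac12\leq|\xi|\leq1$. The Poisson estimate gives $|h(\tilde\Phi(\zeta,\xi))|\leq m_h(\zeta)$ for all $h$. So $\tilde\Phi(\zeta,\xi)$ belongs to the hull of the closed ball of radius $L\epsilon$ about $\tilde f_0(\zeta)$. But its distance from $\tilde f_0(\zeta)$ is at least $1/(2L)$, by \eqref{bilip} and the injectivity of $\Phi(\zeta,\cdot)$. This contradicts the choice of $\epsilon$.
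\end{proof}

\section{The second variation at a maximizing disc}\label{SecVar}

From now on $M$ satisfies one of the assumptions of Proposition \ref{compact}, the number $\epsilon$ is the one found there, and $\tau$ is chosen accordingly for each disc $f_0$.

We call a continuous function $\psi\colon M\to\R$ a {\em supersolution} if there are finitely many compact sets $K_j$ covering $M$, open sets $V_j\supseteq K_j$, smooth functions $\chi_j$ on $V_j$ and Hermitian metrics $k_j$ on $V_j$ such that
\begin{equation}\label{super}
\psi\leq\chi_j\ \mbox{ on }V_j\,,\qquad\psi=\chi_j\,,\quad\theta_{\chi_j}\leq k_j\,,\quad\det k_j\leq e^{\chi_j}\ \mbox{ on }K_j\,.
\end{equation}
Large constants are supersolutions, and the minimum of two supersolutions is a supersolution.

Fix a point $x\in M$, a positive definite Hermitian form $q$ on $T_xM$ and a supersolution $\psi$. For a disc $f$ with $f(0)=x$, or for an element $f$ of one of the sets $\X$ with $f(0)=x$, let
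$$
\F(f):=I(f)-\langle\psi\circ f^*\rangle+q(f'(0))\,,
$$
where $f^*$ denotes the boundary values. The goal of this section is the next estimate.

\begin{prop}\label{variation}
There is a constant $C$, depending only on $(M,\omega)$ and $\psi$, with the following property. For every disc $f_0$ with $f_0(0)=x$ and all $\delta,\eta>0$, there are $f\in\X(f_0,\epsilon,\tau)$ and a real number $B\geq0$ such that
\begin{eqnarray}
&&\F(f)-\delta B\geq\F(f_0)-\eta\,,\label{V1}\\
&&\F(f)\leq q(f'(0))-\log\det q+2nB+n\log(1+C\delta)\,.\label{V2}
\end{eqnarray}
\end{prop}

Two classical results and a lemma enter the proof.

\begin{theorem}[Stegall \cite{Ste}, see also {\cite[Section 5]{Phe}}]\label{stegall}
Let $X$ be a closed bounded subset of a real Hilbert space and let $G\colon X\to[-\infty,\infty)$ be upper semicontinuous, bounded above and not identically $-\infty$. Then there are continuous linear functionals $\lambda$ of arbitrarily small norm such that $G+\lambda$ attains its maximum on $X$.
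\end{theorem}

The result is often stated for real-valued functions on convex sets. To get the form above, apply that version on a ball containing $X$ to the function equal to $\max\{G,-m\}$ on $X$ and to $-m$ elsewhere, with $m$ large.

\begin{theorem}[Wiener-Masani \cite{WM}]\label{factor}
Let $\Gamma$ be a measurable function on $\partial\D$ with values in the positive definite Hermitian matrices, such that $\Gamma$ and $\Gamma^{-1}$ are bounded. Then there is a bounded holomorphic matrix function $S$ on $\D$, with bounded inverse, such that $\bar S^{\,t}\,\Gamma\, S={\rm Id}$ almost everywhere on $\partial\D$.
\end{theorem}

\begin{lemma}\label{spray}
Let $f\in\X$. There are $a>0$, a holomorphic map $F\colon\D\times B_a\to M$ and a holomorphic map $\beta$ from a neighbourhood of $\overline S_\tau\times\overline B_a$ to $B_1$ such that $F(z,0)=f(z)$, $\beta(z,0)=0$, the differentials $\partial_tF(z,t)$ and $\partial_t\beta(z,t)$ are everywhere invertible, and
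$$
F(z,t)=\Phi\bigl(z,\xi_f(z)+\beta(z,t)\bigr)\quad\mbox{on }S_\tau\times B_a\,.
$$
\end{lemma}

\begin{proof}
The map $(z,\xi)\mapsto(z,\Phi(z,\xi))$ is an open embedding. By \eqref{half}, there is thus $r<1-\tau$ such that $\xi_f$ extends to $r<|z|<1$, with $|\xi_f|<1$ and $f=\Phi(z,\xi_f)$ there. Glue $\D\times M$ and $\{|z|>r\}\times B_1$ by the open embedding
$$
(z,y)\mapsto\bigl(z,\Phi(z,\xi_f(z)+y)\bigr)\,,\quad r<|z|<1\,.
$$
The resulting space $Y$ projects onto $\C$. It is Hausdorff, since two points in the same fibre belong to a common piece. Hence $Y\to\C$ is a holomorphic submersion of complex manifolds.

The graph of $f$ in the first piece and the zero section in the second piece form a holomorphic section of $Y\to\C$. Its normal bundle is trivial, as is every holomorphic vector bundle on $\C$. A section of a holomorphic submersion over a Stein base has a neighbourhood which is fibrewise biholomorphic to a neighbourhood of the zero section in its normal bundle \cite[Section 3.3]{For}. Restrict this biholomorphism to $\{|z|<2\}\times B_{2a}$, with $a$ small. Read in the first piece it gives $F$, and read in the second piece it gives $\beta$.
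\end{proof}

\begin{proof}[Proof of Proposition $\ref{variation}$]
Consider the barrier
$$
b(\xi):=-\log\left(1-\frac{|\xi|^2}{\epsilon^2}\right)\in[0,\infty]\,,\quad|\xi|\leq\epsilon\,.
$$
On $B_\epsilon$ its Levi form is at most $\epsilon^{-2}e^{2b}$ times the Euclidean metric. Let $c>0$ be such that $k_j\geq c\,\omega$ on $K_j$ for all $j$, and set $C=L^2/(c\,\epsilon^2)$.

\medskip
We begin by choosing $f$. Since $\X$ is compact, $f\mapsto\xi_f^*$ is a homeomorphism onto a weakly compact subset $X$ of $L^2(\partial\D,\C^n)$. In particular $X$ is closed and bounded, and $\ell(f)$ and $q(f'(0))$ are bounded and norm continuous on $X$. By \eqref{Irough}, the same holds for $\F$. By Fatou's lemma,
$$
G(f):=\F(f)-\delta\langle b(\xi_f^*)\rangle
$$
is upper semicontinuous in the norm topology. Theorem \ref{stegall} provides a real linear functional $\lambda$ of norm at most $\eta$ and a maximum point $f\in\X$ of $G(f)+\lambda(\xi_f^*)$. Put $\xi=\xi_f$ and $B=\langle b(\xi^*)\rangle$. Comparison with $f_0$ shows that $B$ is finite and that \eqref{V1} holds.

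\medskip
Next we construct a frame. Take $F$ and $\beta$ from Lemma \ref{spray}, and let $E(z)=\partial_tF(z,0)$. On $S_\tau$ we have $E=\partial_\xi\Phi(z,\xi)\,\partial_t\beta(z,0)$. So $E$ is bounded with bounded inverse, and has boundary values almost everywhere.

For almost every $\zeta\in\partial\D$, let $j(\zeta)$ be the least index with $f^*(\zeta)\in K_{j(\zeta)}$, and let $k_\zeta$ be the value of $k_{j(\zeta)}$ at $f^*(\zeta)$. By Theorem \ref{factor} there is a bounded holomorphic matrix $S$, with bounded inverse, such that $ES$ is $k_\zeta$-unitary at almost every $\zeta$. The weight
$$
W:=1+C\delta\,e^{2b(\xi^*)}
$$
satisfies
\begin{equation}\label{logW}
0\leq\langle\log W\rangle\leq2B+\log(1+C\delta)\,.
\end{equation}
Hence there is an outer function $h$ with $|h|\leq1$ and $|h|^2=1/W$ almost everywhere on $\partial\D$. We denote by $J_1,\dots,J_n$ the columns of the frame $J:=hES$.

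\medskip
Now we vary $f$. Fix $i$, let $t(z)$ be the $i$-th column of $zh(z)S(z)$ and, for small $s\in\C$, set
$$
f_s(z):=F(z,s\,t(z))\,,\qquad\xi_s(z):=\xi(z)+\beta(z,s\,t(z))\,.
$$
(In this step $s=0$ corresponds to the maximizer $f$.) Then $f_s(0)=x$, $f_s'(0)=f'(0)+sJ_i(0)$ and $|\xi_s-\xi|\leq{\rm const}\,|s||h|$ on $S_\tau$. On $\partial\D$ we have
$$
|h|\leq(C\delta)^{-1/2}e^{-b(\xi^*)}\leq{\rm const}\,(\epsilon-|\xi^*|)\,.
$$
In view of \eqref{half}, there is $s_0>0$ such that, for $|s|<s_0$,
\begin{equation}\label{room}
|\xi_s|\leq1\ \mbox{ on }S_\tau\,,\qquad|\xi_s^*-\xi^*|\leq\tfrac12(\epsilon-|\xi^*|)\ \mbox{ almost everywhere on }\partial\D\,.
\end{equation}
So $f_s\in\X$. After shrinking $s_0$, the point $f_s^*(\zeta)$ stays in a fixed compact subset of $V_{j(\zeta)}$. Define
$$
P_\zeta(s):=u(\zeta,\xi_s^*(\zeta))+\chi_{j(\zeta)}(f_s^*(\zeta))+\delta\,b(\xi_s^*(\zeta))\,.
$$
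By \eqref{Irough} and \eqref{super}, the function
$$
\gamma(s):=\ell(f_s)+\lambda(\xi_s^*)+q(f_s'(0))-\langle P_\zeta(s)\rangle
$$
is at most $G(f_s)+\lambda(\xi_s^*)$, with equality at $s=0$. Therefore $\gamma$ has a local maximum at $0$.

We examine the terms of $\gamma$. Formula \eqref{jensen}, applied to the frame $\partial_tF(z,s\,t(z))$, gives
$$
\ell(f_s,r)=\log|\det E(0)|^2-\left\langle\log|\det\partial_t\beta(z,s\,t(z))|^2\right\rangle_r\,.
$$
Thus $\ell(f_s)$ is harmonic in $s$. So is $\lambda(\xi_s^*)$, because $s\mapsto\xi_s^*$ is holomorphic.

The derivatives of $b$ of order $m\geq1$ are $O((\epsilon-|\xi|)^{-m})$. By \eqref{room} and Cauchy's estimates in $s$, the derivatives of $P_\zeta$ of any fixed positive order are then bounded near $s=0$, uniformly in $\zeta$. We may therefore differentiate under the mean. The derivative of $f_s^*(\zeta)$ at $s=0$ is $v=\zeta J_i(\zeta)$, and $k_\zeta(v)=1/W(\zeta)$. Using \eqref{bilip} and \eqref{super} we obtain
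$$
\partial_s\partial_{\bar s}P_\zeta(0)\leq\theta_{\chi_{j(\zeta)}}(v)+\delta\,\epsilon^{-2}e^{2b(\xi^*(\zeta))}L^2|v|^2\leq W(\zeta)\,k_\zeta(v)=1\,.
$$
The inequality $\partial_s\partial_{\bar s}\gamma(0)\leq0$ now implies $q(J_i(0))\leq1$. This holds for every $i$, so Hadamard's inequality gives
\begin{equation}\label{hadamard}
\log|\det J(0)|^2\leq-\log\det q\,.
\end{equation}

\medskip
Finally, let $r\to1$ in \eqref{jensen} for the frame $E$, and use that $h$ and $\det S$ are outer. Since $ES$ is $k_\zeta$-unitary on the boundary, we get
$$
\log|\det J(0)|^2=I(f)-\langle\log\det k_\zeta\rangle-n\langle\log W\rangle\geq I(f)-\langle\psi\circ f^*\rangle-n\langle\log W\rangle\,.
$$
Combined with \eqref{logW} and \eqref{hadamard}, this is \eqref{V2}.
\end{proof}

\section{Proof of the main result}\label{SecMain}

The passage from a positive current to ampleness rests on the following known facts.

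\begin{theorem}\label{known}
Let $M$ be a compact connected complex manifold of dimension $n$.
\begin{enumerate}
\item[1.] {\rm (Popovici \cite[Theorem 1.3]{Pop})} Let $T\geq0$ be the curvature current, in the class $c_1(\mathcal L)$, of a singular Hermitian metric on a line bundle $\mathcal L$, and let $T_{ac}$ be its absolutely continuous part. Then the volume of $\mathcal L$ is at least $\int_MT_{ac}^n$. If this integral is positive, then $\mathcal L$ is big and $M$ is Moishezon.
\item[2.] {\rm (see \cite[Corollary 1.3]{VP})} If $M$ is Moishezon and contains no rational curves, then $M$ is projective.
\item[3.] {\rm (see \cite[Lemma 2.1]{DT})} If $M$ is projective, contains no rational curves and $K_M$ is big, then $K_M$ is ample.
\end{enumerate}
\end{theorem}

We keep the assumptions of Section \ref{SecVar}. Hyperbolicity is used only in the next statement.

\begin{prop}\label{lower}
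If $M$ is hyperbolic at $x$, then every supersolution $\psi$ satisfies
$$
e^{\psi(x)}\geq\left(\frac ne\right)^n\kappa(x)^{2n}\,.
$$
\end{prop}

\begin{proof}
Take $q=n\,\kappa(x)^2\,\omega_x$, so that $q(f'(0))\leq n$ for every holomorphic map $f\colon\D\to M$ with $f(0)=x$. Let $\Sigma$ be the supremum of $\F$ over all discs centred at $x$. Proposition \ref{variation} with $\delta=2n$ and $\eta=1$ gives, for each such disc $f_0$,
$$
\F(f_0)\leq1+n-\log\det q+n\log(1+2nC)\,,
$$
since the terms containing $B$ cancel. As $C$ does not depend on $f_0$, the number $\Sigma$ is finite.

Now let $\delta>0$ be arbitrary. Choose a disc $f_0$ centred at $x$ with $\F(f_0)\geq\Sigma-\delta^2$, and apply Proposition \ref{variation} with $\eta=\delta^2$. The dilations $z\mapsto f(rz)$ of the resulting map $f$ are discs centred at $x$. By \eqref{Irough} and dominated convergence, the value of $\F$ on them tends to $\F(f)$ as $r\to1$. So $\F(f)\leq\Sigma$, and \eqref{V1} gives
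$$
B\leq2\delta\,,\qquad\F(f)\geq\Sigma-2\delta^2\,.
$$
Inserting these in \eqref{V2} and letting $\delta\to0$, we find $\Sigma\leq n-\log\det q$. The constant disc shows that $\Sigma\geq-\psi(x)$. Since $\det q=n^n\kappa(x)^{2n}$, the proof is complete.
\end{proof}

The next step is Perron's method for the complex Monge-Amp\`ere equation in the viscosity sense, for which we refer to \cite{EGZ}. We give the argument in full, because the class $c_1(K_M)$ is not known to be positive and the envelope need not be bounded.

\begin{prop}\label{perron}
Let $\varphi$ be the pointwise infimum of all supersolutions. If $\varphi\not\equiv-\infty$, then $\varphi$ is integrable, $\theta_\varphi$ is a closed positive current and
$$
(\theta_\varphi)_{ac}^n\geq e^\varphi\,\omega^n\quad\mbox{almost everywhere.}
$$
\end{prop}

\begin{proof}
The function $\varphi$ is upper semicontinuous and bounded above. We claim that, if $\chi$ is smooth near a point $p$, $\chi\geq\varphi$ and $\chi(p)=\varphi(p)$, then
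\begin{equation}\label{visc}
\theta_\chi(p)>0\quad\mbox{and}\quad\det\theta_\chi(p)\geq e^{\chi(p)}\,.
\end{equation}
Otherwise there is a positive definite form $k$ at $p$ with $k>\theta_\chi(p)$ and $\det k<e^{\chi(p)}$. Extend $k$ with constant coefficients in coordinates $w$ centred at $p$. For small $a,r>0$, the function
$$
\chi':=\chi+a\left(|w|^2-\frac{r^2}2\right)
$$
satisfies $\theta_{\chi'}\leq k$ and $\det k\leq e^{\chi'}$ on $|w|\leq r$. Moreover $\chi'>\varphi$ on the sphere $|w|=r$. As the sphere is compact and supersolutions are closed under finite minima, some supersolution $\psi$ is smaller than $\chi'$ on it.

Let $\psi'$ be equal to $\min\{\psi,\chi'\}$ on $|w|<r$ and to $\psi$ elsewhere. This is a supersolution: intersect the sets $K_j$ of $\psi$ with $\{\psi'=\psi\}$, and add the compact subset $\{\chi'\leq\psi\}$ of the open ball, with the data $\chi'$ and $k$. But $\psi'(p)<\varphi(p)$, which is absurd. This proves \eqref{visc}.

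\medskip
Consider a coordinate ball $\overline B_{4r}$ such that $\varphi$ is finite at some point of $B_r$. Put $v=\varphi+\log\det(g_{j\bar k})$ and
$$
v_m(w):=\max_{w'\in\overline B_{4r}}\left(v(w')-m|w-w'|^2\right),\quad w\in B_r\,.
$$
The functions $v_m$ are semiconvex and decrease to $v$. For $m$ large, the maximum is attained at an interior point $w'$.

Suppose that $v_m$ has a second order Taylor expansion at $w$. Add $a|\cdot-w|^2$, with $a>0$, to the Taylor polynomial, translate it by $w'-w$, and add the constant $m|w-w'|^2$. The result touches $v$ from above at $w'$. Applying \eqref{visc} and letting $a\to0$, we see that the complex Hessian of $v_m$ at $w$ is nonnegative, with determinant at least $e^{v(w')}\geq e^{v_m(w)}\geq e^{v(w)}$.

By Alexandrov's theorem this holds for almost every $w$, and the singular part of the Hessian of a semiconvex function is nonnegative. By the arithmetic-geometric mean inequality, for every positive definite Hermitian matrix $(A^{j\bar k})$ of determinant $1$,
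\begin{equation}\label{linear}
\sum_{j,k}A^{j\bar k}\,\partial_j\partial_{\bar k}v_m\geq n\,e^{v/n}
\end{equation}
in the sense of distributions. Hence the $v_m$ are plurisubharmonic on $B_r$, and so is their decreasing limit $v\not\equiv-\infty$. It follows that the closure of $\{\varphi>-\infty\}$ is open, so it is all of $M$. Thus $\varphi$ is integrable and $\theta_\varphi\geq0$.

Inequality \eqref{linear} passes to the limit $v$. Its right-hand side is a function, so it also holds for the absolutely continuous part of the Hessian of $v$. Taking the infimum over a countable dense set of matrices $A$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
Condition 1 implies \eqref{MP}, so in both cases the previous results apply. Let $\varphi$ be the infimum of all supersolutions. By Proposition \ref{lower},
$$
e^\varphi\geq\left(\frac ne\right)^n\kappa^{2n}\quad\mbox{on }M\,.
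$$
In particular $\varphi$ is finite at a hyperbolic point. By Proposition \ref{perron}, $T=\frac1{2\pi}\theta_\varphi$ is a positive current. It is the curvature current of the singular metric on $K_M$ defined by the volume form $e^\varphi\omega^n$. Part 1 of Theorem \ref{known} gives
\begin{equation}\label{vol2}
{\rm vol}(K_M)\geq\frac1{(2\pi)^n}\int_Me^\varphi\,\omega^n>0\,,
\end{equation}
where the last inequality holds because $\varphi$ is finite almost everywhere. Hence $K_M$ is big and $M$ is Moishezon.

Next, $M$ contains no rational curves. Indeed, let $\nu\colon\mathbb{CP}^1\to M$ be holomorphic and nonconstant. It cannot lift to a Stein manifold, which excludes condition 2. Moreover, as $R\to\infty$, the derivative of $z\mapsto\nu(Rz)$ tends to zero on $|z|=\frac12$, while its maximum on $|z|\leq\frac12$ tends to infinity. This contradicts \eqref{MP}.

Parts 2 and 3 of Theorem \ref{known} now show that $M$ is projective and $K_M$ is ample. In particular ${\rm vol}(K_M)=\int_Mc_1(K_M)^n$, and \eqref{volume} follows from \eqref{vol2} and the lower bound for $e^\varphi$.
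\end{proof}

\begin{cor}\label{lang}
Let $(M,\omega)$ satisfy condition $1$ or condition $2$ of Theorem $\ref{main}$. Then $M$ is projective and $K_M$ is ample in each of the following cases:
\begin{enumerate}
\item[a.] $M$ is Kobayashi hyperbolic modulo a closed subset $Z\neq M$, for instance $M$ is pseudo-hyperbolic;
\item[b.] some covering of $M$ carries a bounded plurisubharmonic function which is smooth and strictly plurisubharmonic near one point.
\end{enumerate}
\end{cor}

\begin{proof}
In case a, take $x\notin Z$ and a small coordinate ball about $x$. The Kobayashi pseudodistance from $x$ is continuous and positive on the boundary of the ball, so it has a positive lower bound there. Hence there is $r>0$ such that every holomorphic map $f\colon\D\to M$ with $f(0)=x$ sends $\{|z|<r\}$ into the ball. Cauchy's estimate gives $\kappa(x)>0$.

In case b, the covering is hyperbolic at the given point by a theorem of Sibony \cite{Sib}. Since discs lift, $M$ is hyperbolic at its image. In both cases Theorem \ref{main} applies.
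\end{proof}

\section{A generalization to Finsler metrics and immersed manifolds}

The curvature assumption entered the proof only through inequality \eqref{MP}, which has other sources. Let $Y_1$ and $Y_2$ be compact complex manifolds, possibly reduced to a point, such that:
\begin{enumerate}
\item[i.] every holomorphic map $\C\to Y_1$ is constant;

\vspace{0.1cm}
\item[ii.] $Y_2$ has a continuous Finsler metric $\|\cdot\|$, positive on nonzero vectors, such that $\log\|f'\|$ is subharmonic for every holomorphic map $f\colon\D\to Y_2$.
\end{enumerate}

\begin{prop}\label{general}
Let $M$ be a compact connected complex manifold admitting a holomorphic immersion into $Y_1\times Y_2$. If $M$ is hyperbolic at one point, then $M$ is projective, $K_M$ is ample, and \eqref{volume} holds for every Hermitian metric $\omega$ on $M$.
\end{prop}

\begin{proof}
Fix Hermitian metrics on $M$ and $Y_1$. For a holomorphic map $f\colon\D\to M$, let $f_1$ and $f_2$ be the induced maps to $Y_1$ and $Y_2$. By compactness, $|f'|$ is comparable to $|f_1'|+\|f_2'\|$, with constants independent of $f$. Brody's theorem \cite{Bro} gives $|f_1'(z)|\leq{\rm const}/(1-|z|)$, and $\|f_2'\|$ satisfies the maximum principle. Hence \eqref{MP} holds for some $\Lambda$, and Sections \ref{SecComp}--\ref{SecMain} apply unchanged.
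\end{proof}

When $Y_1$ is a point and the metric of $Y_2=M$ is Hermitian, Proposition \ref{general} is the first case of Theorem \ref{main}. When $Y_2$ is a point and $Y_1=M$, it gives back the theorem of \cite{QT,LSWZ} on compact hyperbolic manifolds.

\end{document}
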